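\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PR}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\goH}{\mathfrak H}
\newcommand{\gon}{\mathfrak n}
\newcommand{\bcA}{\mathscr A}
\newcommand{\bcL}{\mathscr L}
\newcommand{\bcO}{\mathscr O}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Integral Hodge classes on abelian fourfolds]
{The integral Hodge conjecture for very general abelian fourfolds of arbitrary polarization type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent Let $A$ be a very general complex abelian fourfold with a polarization of type $(d_1,d_2,d_3,d_4)$. We determine the image of the integral cycle class map of $A$. For $k=2,3$, the generator of the group of Hodge classes in $H^{2k}(A,\ZZ)$ is algebraic if and only if $d_{k+1}/d_{k-1}$ is even, and twice this generator is always algebraic. The obstruction is the volume bounded by the projection of a cycle to a real torus. The cycles in the critical case $(1,1,2,2)$ come from $W(E_6)$-covers of $\PR^1$ with two branch points of type $4A_1$.
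\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to decide which integral cohomology classes on a very general polarized abelian fourfold are algebraic. If $A$ is a very general abelian variety of dimension $g$ with a polarization $\ell\in H^2(A,\ZZ)$ of type $(d_1,\dots,d_g)$, then the group of Hodge classes in $H^{2k}(A,\ZZ)$ is generated by the minimal class
$$
\theta_k=\frac{\ell^k}{k!\,d_1\cdots d_k}\;,
$$
see \cite{Mattuck}. The integral Hodge conjecture for $A$ is thus the question whether all $\theta_k$ are algebraic.

For curve classes and principal polarizations the question goes back to \cite{BartonClemens}, and it is related to stable rationality of threefolds by \cite{VoisinCubic}. The answer is positive for $g\leq3$, \cite{Grabowski}. Engel, de Gaay Fortman and Schreieder proved that it is negative for principal polarizations whenever $g\geq4$ and $2\leq k\leq g-1$, \cite{EGFS}. Their proof uses degenerations attached to regular matroids, and further divisibility results in the principal case were obtained in \cite{EngelSchreieder}. By isogenies of odd degree, \cite{EGFS} settles the fourfolds with $d_4/d_1$ odd. Two positive cases follow from classical constructions. If $d_4/d_3$ is even, the algebraicity of $\theta_3$ can be deduced from the dominance of the Prym map for double covers of genus $3$ curves with four branch points, \cite{BCV}, \cite{NR}. If $d_2/d_1$ is even, the algebraicity of $\theta_2$ comes from semi-homogeneous bundles. This leaves open, among others, the curve class for the type $(1,2,2,2)$, the surface class for $(1,1,1,2)$, and both classes for $(1,1,2,2)$.

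In the first half of the paper we show that no odd multiple of $\theta_k$ is algebraic if $d_{k+1}/d_{k-1}$ is odd (Theorem \ref{negative}). We project a cycle of complex dimension $p$ to a real torus of dimension $2p+1$, in which it bounds, and take the volume of a bounding chain modulo $\ZZ$. This invariant is akin to the harmonic volume of \cite{Harris} and to the tropical invariant of \cite{Zharkov}. By Nori's rigidity theorem, \cite{Nori}, it does not change when the fourfold moves. It tends to zero at a suitable cusp, so it vanishes. On the other hand, an odd multiple of $\theta_k$ forces one of these volumes to be $1/2$. The argument does not use \cite{EGFS}, and it includes a short proof of the principal case.

In the second half we prove the converse. The main point is to find a curve whose class is an odd multiple of $\theta_3$ on a general fourfold of type $(1,1,2,2)$. We use Kanev's covers of $\PR^1$ with monodromy group $W(E_6)$, \cite{Kanev}. When all local monodromies are reflections, they give six times the minimal class on a principally polarized variety. We allow two local monodromies to be products of four commuting reflections. This enlarges the period lattice just enough to remove the factor $2$ from $6$, and leaves $11$ parameters. The degeneration method of \cite{ADFIO} shows that they dominate the $10$-dimensional moduli space (Theorem \ref{curves}).

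Together the two halves give the image of the cycle class map for every polarization type (Theorem \ref{main}). In particular, a very general polarized abelian fourfold satisfies the integral Hodge conjecture if and only if both $d_3/d_1$ and $d_4/d_2$ are even.

\section{Notation and terminology}
\label{notation}

All varieties are defined over $\CC$. A class is algebraic if it is a $\ZZ$-linear combination of classes of subvarieties. We identify homology and cohomology by Poincar\'e duality.

Fix positive integers $d_1\,|\,d_2\,|\,d_3\,|\,d_4$. Let $H$ be the lattice with basis $e_1,f_1,\dots,e_4,f_4$, let $x_i,y_i$ be the dual basis of $H^\vee$, and let $X=H_\RR/H$. Then $H_n(X,\ZZ)=\wedge^nH$, and we regard elements of $\wedge^nH^\vee_\RR$ as constant forms on $X$. Put
$$
\ell=\sum_i d_i\,x_i\wedge y_i\;.
$$
The Siegel space $\goH$ is the space of complex structures on $H_\RR$ for which $\ell$ is a positive $(1,1)$-form. Each $\tau\in\goH$ makes $X$ into a polarized abelian fourfold $X_\tau$ with a flat K\"ahler metric. If $t_i=e_i\wedge f_i$, then, as homology classes,
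\begin{equation}
\label{classes}
\theta_3=\gamma=\sum_i\frac{d_4}{d_i}\,t_i
\qquad\hbox{and}\qquad
\theta_2=\sum_{i<j}\frac{d_3d_4}{d_id_j}\,t_i\wedge t_j\;.
\end{equation}
We write $\gamma$ when we think of $\theta_3$ as a skew form on $H^\vee$. Dividing $\ell$ by $d_1$ does not change these classes.

Let $\Gamma$ be a torsion free congruence subgroup in the automorphism group of $(H,\ell)$. Then $M=\Gamma\backslash\goH$ is a nonsingular quasi-projective variety carrying a universal abelian scheme $\bcA\to M$. The relative Chow variety of $\bcA$ has countably many components, each proper over $M$. Hence, for a given integer $m$, the locus where $m\theta_k$ is algebraic is a countable union of Zariski closed subsets of $M$. If $m\theta_k$ is algebraic on $X_\tau$ for a very general $\tau$, or for all $\tau$ in a nonempty open subset of $\goH$, then it is algebraic for every $\tau$. In that case we simply say that $m\theta_k$ {\it is algebraic}. The same remarks apply in any dimension.

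Chains are piecewise smooth, have integer coefficients, and are regarded as currents. In particular, an $n$-chain supported on a submanifold of dimension less than $n$ is zero. We write $\TT^n$ for $\RR^n/\ZZ^n$ with its standard metric. The {\it volume} of an $n$-chain in $\TT^n$ is the integral of $dz_1\wedge\dots\wedge dz_n$ over it. Modulo $\ZZ$, it depends only on the boundary of the chain. The {\it mass} of a chain is its unsigned Riemannian measure, counted with multiplicities.

\section{Nori's theorem}
\label{s-nori}

Let $k\in\{2,3\}$ and $p=4-k$, and suppose that $m\theta_k$ is algebraic. Choose a cycle of this class on the geometric generic fibre of $\bcA\to M$, resolve its components and spread them out. We obtain a dense Zariski open subset $M^\circ\subset M$, a connected finite \'etale cover $B\to M^\circ$, finitely many smooth projective families $Y_a\to B$ of relative dimension $p$ with $B$-morphisms to $\bcA\times_MB$, and integers $n_a$, such that the image $Z_b$ of $\sum n_aY_{a,b}$ has class $m\theta_k$ for all $b$.

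The preimage $\goH^\circ$ of $M^\circ$ is connected, open and dense in $\goH$, and the universal cover $\tilde B$ of $B$ maps onto it. Over $\tilde B$ the abelian scheme is differentiably the product with $X$. Thus we have a family of $2p$-cycles $Z_b$ in the fixed torus $X$, parametrized by $b\in\tilde B$.

Let $T_i\subset X$ be the oriented $2$-torus spanned by $e_i,f_i$. Replacing $t_i$ by $T_i$ and $t_i\wedge t_j$ by $T_i\times T_j$ in (\ref{classes}), and multiplying by $m$, we get a cycle $Z_{\rm lin}$ homologous to $Z_b$. Choose a chain $G_b$ with
$$
\partial G_b=Z_b-Z_{\rm lin}\;.
$$
Integration of constant forms over $G_b$ defines an element
$$
u(b)\in\wedge^{2p+1}H_\RR\,/\wedge^{2p+1}H\;,
$$
which does not depend on the choice of $G_b$. By Ehresmann's theorem, $Z_b$ varies locally by smooth homotopies, so that $u$ is continuous. Put
$$
V=\wedge^{2p+1}H_\QQ\,/\,(\gamma^p\wedge H_\QQ)\;,
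$$
let $V_\ZZ$ be the image of $\wedge^{2p+1}H$ in $V$, and let $\bar u(b)$ be the image of $u(b)$ in $V_\RR/V_\ZZ$.

The next statement is a form of Nori's theorem on normal functions of generic abelian varieties, \cite{Nori}; see also \cite{KeastKerr}. Since we need it for cycles which are not homologous to zero, we include the proof. It follows the argument of Green and Voisin, \cite{Green}.

\begin{theorem}
\label{nori}
The map $\bar u:\tilde B\to V_\RR/V_\ZZ$ is constant.
\end{theorem}

\begin{proof}
For $p=1$ the space $V$ is the irreducible representation of ${\rm Sp}_8$ whose highest weight is the third fundamental weight $\varpi_3$. For $p=2$ it is the same representation, because multiplication by $\gamma$ identifies $\wedge^3H_\QQ$ with $\wedge^5H_\QQ$. After a Tate twist, $V$ is a variation of Hodge structures of weight $-1$ over $\goH$, and $\Gr^q=F^q/F^{q+1}$ is nonzero exactly for $-2\leq q\leq1$.

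The automorphism $-1$ of $X$ preserves $Z_{\rm lin}$ and acts by $-1$ on constant forms of odd degree. The chain $G_b-(-1)_*G_b$ therefore has periods $2u(b)$, and its boundary is the algebraic cycle $Z_b-(-1)_*Z_b$. Hence $2\bar u$ is the normal function of this cycle, projected to the intermediate Jacobian of $V$. It is defined over $B$, and it is holomorphic and horizontal, \cite[Chapter 7]{VoisinBook}. This means that it lifts locally to a holomorphic section $v$ of $V\otimes\bcO$ with $dv\in F^{-1}\otimes\Omega^1$.

We claim that the complex
\begin{equation}
\label{koszul}
\Gr^q\longrightarrow\Gr^{q-1}\otimes\,\Omega^1\longrightarrow\Gr^{q-2}\otimes\,\Omega^2
\end{equation}
is exact in the middle for every $q\geq0$. The tangent space to $\goH$ at any point is the nilradical $\gon$ of the parabolic subalgebra of $\mathfrak{sp}_8$ attached to the long simple root $\alpha$. The sum over $q$ of the middle cohomology groups of (\ref{koszul}) at that point is $H^1(\gon,V_\CC)$. By Kostant's theorem, \cite{Kostant}, this is the irreducible module over the Levi subalgebra with highest weight
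$$
\varpi_3-(\langle\varpi_3,\alpha^\vee\rangle+1)\alpha=\varpi_3-\alpha\;.
$$
The equality holds because $\alpha$ is the fourth simple root; it fails for abelian threefolds. The weight $\varpi_3$ occurs in $V_\CC^\gon=\Gr^{-2}$. Comparing the characters of the centre of the Levi subalgebra, we see that all of $H^1(\gon,V_\CC)$ comes from $\Hom(\gon,\Gr^{-2})$, that is, from $q=-1$. This proves the claim.

Suppose that $dv\in F^{q-1}\otimes\Omega^1$ with $q\geq0$. As $dv$ is closed, its image in the middle term of (\ref{koszul}) is a cocycle. Subtracting a local section of $F^q$ from $v$, we get a lift with $dv\in F^q\otimes\Omega^1$. Since $F^2=0$, after three steps we have a constant lift.

A vector of $V_\CC$ which lies in $F^0$ over an open subset of $\goH$ does so over all of $\goH$. Such vectors form a proper subrepresentation, so they are zero. Therefore constant lifts are unique up to $V_\ZZ$, and a single vector $v\in V_\CC$ lifts $2\bar u$ over $\tilde B$. Moreover, $gv-v\in V_\ZZ$ for all $g$ in the image of $\pi_1(B)$. This image has finite index in $\Gamma$, so it has no nonzero invariants in $V_\RR$. The imaginary part of $v$ is invariant, whence $v$ is real and $2\bar u$ is constant. Since $\bar u$ is continuous and $\tilde B$ is connected, $\bar u$ is constant too.
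\end{proof}

\section{The volume obstruction}

We begin with two elementary facts about real tori.

\begin{lemma}
\label{isoperimetric}
There is a constant $\kappa_n$ such that, for every $n$-chain $G$ in $\TT^n$, the distance from the volume of $G$ to $\ZZ$ is at most $\kappa_n$ times the mass of $\partial G$.
\end{lemma}

\begin{proof}
As a current, $G$ is an integer valued function $\phi$ on $\TT^n$. Its mean value $\bar\phi$ is the volume of $G$, and its total variation is the mass of $\partial G$. Almost everywhere, $|\phi-\bar\phi|$ is at least the distance from $\bar\phi$ to $\ZZ$. The Poincar\'e inequality for functions of bounded variation bounds $\int|\phi-\bar\phi|$ by a constant times the total variation.
\end{proof}

Let $\xi_1,\eta_1,\xi_2,\eta_2,\xi_3,\eta_3$ be the standard basis of $P=H^1(\TT^6,\ZZ)$. Let $W_r\subset\TT^6$ be the coordinate $2$-torus oriented by $\xi_r\wedge\eta_r$, and put
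$$
W=W_1+W_2+W_3\;.
$$
Integration over $W$ is the standard symplectic form on $P$. By a {\it Lagrangian triple} we mean a triple $\alpha=(\alpha_1,\alpha_2,\alpha_3)$ of linearly independent and pairwise orthogonal elements of $P$. It defines a homomorphism $\alpha:\TT^6\to\TT^3$, and the cycle $\alpha_*W$ is homologous to zero. Let $v(\alpha)\in\RR/\ZZ$ be the volume of a chain with boundary $\alpha_*W$.

\begin{lemma}
\label{half}
Let $n$ be an integer. Suppose that there is a homomorphism $\chi:\wedge^3P\to\RR/\ZZ$ with $\chi(\alpha_1\wedge\alpha_2\wedge\alpha_3)=n\,v(\alpha)$ for all Lagrangian triples $\alpha$. Then $n$ is even.
\end{lemma}

\begin{proof}
Call a Lagrangian triple split if, for some $r$, the element $\alpha_1$ is $\xi_r$ or $\eta_r$, while $\alpha_2$ and $\alpha_3$ involve neither $\xi_r$ nor $\eta_r$. A split triple maps $W_r$ to a circle, and the other two tori into $\{0\}\times\TT^2$. Then $\alpha_*W$ is a multiple of $\{0\}\times\TT^2$. Being homologous to zero, it vanishes, and $v(\alpha)=0$.

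Now consider the Lagrangian triple
$$
\alpha=(\xi_1+\eta_2+\eta_3,\;\xi_2+\eta_1,\;\xi_3+\eta_1)\;.
$$
Omitting the wedge signs, we have
\begin{align*}
\alpha_1\alpha_2\alpha_3={}&\xi_1\xi_2\xi_3+\eta_1(\xi_3-\xi_2)(\eta_2+\eta_3)\\
&+\xi_3(\xi_1\eta_1-\xi_2\eta_2)-\xi_2(\xi_1\eta_1-\xi_3\eta_3)
\end{align*}
and, for $s=2,3$,
$$
\xi_1\eta_1-\xi_s\eta_s=(\xi_1+\xi_s)(\eta_1-\eta_s)+\xi_1\eta_s-\xi_s\eta_1\;.
$$
Thus $\alpha_1\alpha_2\alpha_3$ is an integral combination of the products of split triples. It follows that $n\,v(\alpha)=0$.

Let $\varepsilon_1,\varepsilon_2,\varepsilon_3$ be the standard basis of $\ZZ^3$. The map $\alpha$ takes the oriented bases of $W_1$, $W_2$, $W_3$ to $(\varepsilon_1,\varepsilon_2+\varepsilon_3)$, $(\varepsilon_2,\varepsilon_1)$, $(\varepsilon_3,\varepsilon_1)$ respectively. Writing $S(\varepsilon)$ for the circle in the direction $\varepsilon$, we obtain
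$$
\alpha_*W=S(\varepsilon_1)\times\bigl(S(\varepsilon_2+\varepsilon_3)-S(\varepsilon_2)-S(\varepsilon_3)\bigr)\;.
$$
The second factor bounds a triangle of area $1/2$ in $\TT^2$. Hence $v(\alpha)=1/2$, and $n$ is even.
\end{proof}

\begin{theorem}
\label{negative}
Let $k\in\{2,3\}$. If $m\theta_k$ is algebraic on a very general abelian fourfold of type $(d_1,d_2,d_3,d_4)$, then $m\,d_{k+1}/d_{k-1}$ is even.
\end{theorem}

\begin{proof}
We keep the notation of Section \ref{s-nori} and put $n=m\,d_{k+1}/d_{k-1}$. Let $I=\{k-1,k,k+1\}$, and let $j$ be the remaining index, so that $j=1$ for $k=3$ and $j=4$ for $k=2$. Define a homomorphism $\varphi:X\to\TT^6$ by letting the three pairs $(\xi_r,\eta_r)$ pull back to the pairs
$$
\Bigl(\frac{d_i}{d_{k-1}}\,x_i,\;y_i\Bigr)\;,\qquad i\in I\;.
$$
We view $P$ as a sublattice of $H^\vee$. Then
\begin{equation}
\label{ell}
\ell=d_{k-1}\sum_r\xi_r\wedge\eta_r+d_j\,x_j\wedge y_j\;,
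\end{equation}
and $\gamma$ restricts to a multiple of the standard symplectic form on $P$.

Let $\alpha$ be a Lagrangian triple. Let $\pi:X\to\TT^{2p+1}$ be the homomorphism given by the forms
$$
(\alpha_1,\alpha_2,\alpha_3)\quad\hbox{if }k=3\;,\qquad
(\alpha_1,\alpha_2,\alpha_3,x_4,y_4)\quad\hbox{if }k=2\;,
$$
and let $\omega_\alpha$ be the exterior product of these forms. For $i\in I$, the map $\varphi$ takes $T_i$ onto the corresponding torus $W_r$ with degree $d_i/d_{k-1}$. Formula (\ref{classes}) now gives
$$
\pi_*Z_{\rm lin}=n\,\alpha_*W\quad\hbox{if }k=3\;,\qquad
\pi_*Z_{\rm lin}=n\,\alpha_*W\times\TT^2\quad\hbox{if }k=2\;.
$$
Indeed, in the first case $T_1$ maps to a point, and in the second case the $4$-tori not involving $T_4$ map into $\TT^3\times\{0\}$. Therefore $\pi_*Z_b$ bounds a chain whose volume modulo $\ZZ$ is
\begin{equation}
\label{volume}
\langle u(b),\omega_\alpha\rangle+n\,v(\alpha)\;.
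\end{equation}

The skew form $\gamma$ vanishes on every pair of factors of $\omega_\alpha$, except for the pair $x_4,y_4$ when $k=2$. So there are no $p$ disjoint pairs of factors on which $\gamma$ is nonzero, and $\omega_\alpha$ vanishes on $\gamma^p\wedge H_\QQ$. By Theorem \ref{nori}, the quantity (\ref{volume}) does not depend on $b$.

We show that it is zero. By (\ref{ell}), and since $\alpha$ is Lagrangian, there are $\beta_r\in P_\RR$ such that
$$
\ell=\sum_r\alpha_r\wedge\beta_r+d_j\,x_j\wedge y_j\;.
$$
For $0<\epsilon<1$, consider the point of $\goH$ at which $\epsilon^{-1}\alpha_r+\sqrt{-1}\,\epsilon\beta_r$ and $x_j+\sqrt{-1}\,y_j$ have type $(1,0)$. In its K\"ahler metric, $|\alpha_r|=\epsilon$ and $|x_j|=|y_j|\leq1$. As $\goH^\circ$ is dense, there is $b\in\tilde B$ whose metric satisfies $|\alpha_r|\leq2\epsilon$ and $|x_j|,|y_j|\leq2$. Any $2p$ factors of $\omega_\alpha$ include at least two of the forms $\alpha_r$. Hence $\pi$ multiplies $2p$-dimensional measure in this metric by at most a constant times $\epsilon^2$.

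The maps from the varieties $Y_{a,b}$ to the abelian fourfold are holomorphic. By Wirtinger's formula, the mass of $Z_b$ in the K\"ahler metric is at most
$$
\sum_a|n_a|\int_{Y_{a,b}}\frac{\ell^p}{p!}\;,
$$
and this number does not depend on $b$. So the mass of $\pi_*Z_b$ can be made arbitrarily small, and (\ref{volume}) vanishes by Lemma \ref{isoperimetric}.

Fixing one point $b$, we have $n\,v(\alpha)=-\langle u(b),\omega_\alpha\rangle$ for all Lagrangian triples $\alpha$. The right hand side is the value at $\alpha_1\wedge\alpha_2\wedge\alpha_3$ of a homomorphism on $\wedge^3P$. By Lemma \ref{half}, $n$ is even.
\end{proof}

\section{Curves from $W(E_6)$-covers}

Let $h,E_1,\dots,E_6$ be the standard basis of the Picard lattice of a cubic surface. Let $\Lambda$ be the orthogonal complement of the canonical class, with the positive definite form $(x,y)=-x\cdot y$. This is the root lattice $E_6$, of discriminant $3$. The roots
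$$
r_i=E_i-E_{i+1}\quad(1\leq i\leq5)\;,\qquad r_6=h-E_1-E_2-E_4
$$
form a basis of $\Lambda$, though not a system of simple roots. The reflections $s_i$ in these roots generate $W(E_6)$, and $(s_i-1)\Lambda=\ZZ r_i$. In particular, the group of coinvariants of $\Lambda$ is zero. Let $\Sigma$ be the set of the classes of the $27$ lines. Then
\begin{equation}
\label{six}
\sum_{l\in\Sigma}(x\cdot l)(y\cdot l)=6\,(x,y)\;,\qquad x,y\in\Lambda\;.
\end{equation}
Indeed, both sides are invariant forms, and a root has intersection $\pm1$ with twelve lines and is orthogonal to the others.

Let $D\subset\Lambda$ be the sublattice orthogonal to the three coplanar lines $h-E_a-E_{a+3}$, where $a=1,2,3$. In the basis $r_i$,
\begin{equation}
\label{D}
D=\Bigl\{\sum c_ir_i\;\Big|\;c_1+c_4=c_2+c_5=c_3+c_6\Bigr\}\;.
\end{equation}
It contains the pairwise orthogonal roots $\rho_a=E_a-E_{a+3}$, for $a=1,2,3$, and $\rho_4=2h-\sum E_i$. Let $w$ be the product of the four reflections in these roots. It acts by $-1$ on $D$ and trivially on $D^\perp$.

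Since $\Lambda$ is even and contains $\frac12\sum\rho_a$, the lattice $D$ consists of the sums $\sum m_a\rho_a$ with all $m_a$ in $\ZZ$ or all $m_a$ in $\frac12+\ZZ$. We have $(1-w)x=\sum(x,\rho_a)\rho_a$, and $\sum(x,\rho_a)$ is even for $x\in\Lambda$. Taking $x\in D$, $x=r_1$ and $x=r_2$, we see that $(1-w)\Lambda$ consists of all integral sums with $\sum m_a$ even. Therefore
\begin{equation}
\label{torsion}
\bigl(\Lambda/(1-w)\Lambda\bigr)_{\rm tors}=D/(1-w)\Lambda\simeq(\ZZ/2)^2\;.
\end{equation}

Let $U$ be the complement of $14$ points in $\PR^1$, and let $g_1,\dots,g_{14}$ be standard generators of $\pi_1(U)$, with product $1$. Let $\bcL$ be the local system with fibre $\Lambda$ on which these generators act by
$$
s_1,\,s_1,\,s_2,\,s_2,\,\dots,\,s_6,\,s_6,\,w,\,w\;.
$$
The action on $\Sigma$ defines a connected cover $C^\circ\to U$ of degree $27$. Let $C$ be the nonsingular completion of $C^\circ$. The equivariant map $x\mapsto(x\cdot l)_l$ from $\Lambda$ to $\ZZ^\Sigma$ induces a homomorphism $H^1(U,\bcL)\to H^1(C^\circ,\ZZ)$, which is injective modulo torsion.

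Let $N$ be the image of the group of those classes in $H^1(U,\bcL)$ whose restrictions to the loops around the punctures are torsion. The elements of $N$ have no residues, so that
$$
N\subset H^1(C,\ZZ)\;.
$$
The orthogonal projector of $\QQ^\Sigma$ onto $\Lambda_\QQ$ commutes with $W(E_6)$. It is thus given by a rational combination of the components of $C\times_{\PR^1}C$. The image of this correspondence in $H^1(C,\QQ)$ is $N_\QQ$, and so $N$ is a Hodge substructure.

\begin{lemma}
\label{type}
The lattice $N$ has rank $8$. It has a symplectic basis $\lambda_i,\mu_i$ for the cup product of $C$, such that the numbers $b_i=\langle\lambda_i,\mu_i\rangle$ are positive, $b_1\equiv b_2\equiv2\pmod4$, and $b_3,b_4$ are odd.
\end{lemma}

\begin{proof}
We work with coefficients in the localization $R=\ZZ_{(2)}$, over which $\Lambda$ is unimodular. The coinvariants of $\Lambda$ vanish, so $H^2_c(U,\bcL)=0$. By duality, $\Lambda/2\Lambda$ has no invariants. Hence $H^1(U,\bcL)$ is free, of rank $12\cdot6=72$. Consider the exact sequence
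$$
H^1_c(U,\bcL)\longrightarrow H^1(U,\bcL)\longrightarrow
\bigoplus_{i=1}^{14}\Lambda_R/(g_i-1)\Lambda_R\longrightarrow0\;.
$$
The direct sum has rank $12\cdot5+2\cdot2=64$. By (\ref{torsion}), its torsion subgroup is $(\ZZ/2)^4$, and $N_R$ is the preimage of this subgroup. So $N$ has rank $8$, and $N_R/N_0\simeq(\ZZ/2)^4$, where $N_0$ is the image of $H^1_c(U,\bcL)$.

The form on $\Lambda$ gives a pairing between $H^1_c(U,\bcL)$ and $H^1(U,\bcL)$, which is perfect modulo torsion by Poincar\'e duality. It induces a nondegenerate skew form $\psi$ on $N_\QQ$. As $N_R$ is saturated in $H^1(U,\bcL)$, every linear form $N_R\to R$ is the pairing with a compactly supported class. Thus $N_0$ is the dual lattice of $N_R$ with respect to $\psi$. It follows that the elementary divisors of $\psi$ are $(1,1,2,2)$ on $N_0$, and $(1,1,\frac12,\frac12)$ on $N_R$. By (\ref{six}), the cup product of $C$ restricts to $6\psi$ on $N$. Its elementary divisors are therefore $(2,2,1,1)$, up to units of $R$.
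\end{proof}

We now let the $14$ points move in their Teichm\"uller space. The Hodge structure on $N$ gives a holomorphic period map from this $11$-dimensional space to the $10$-dimensional Siegel space of $N$. To compute its rank we use a maximal degeneration, as in \cite{ADFIO}.

\begin{lemma}
\label{dominant}
The image of the period map of $N$ has nonempty interior.
\end{lemma}

\begin{proof}
Put $\delta_i=g_{2i-1}g_{2i}$ for $1\leq i\leq7$. The eleven loops
$$
\delta_1,\dots,\delta_6\qquad\hbox{and}\qquad\delta_1\delta_2\cdots\delta_m\quad(2\leq m\leq6)
$$
are represented by disjoint simple closed curves which form a pants decomposition of $U$. Pinching them gives a point of $\overline M_{0,14}$ at which eleven boundary divisors meet.

Each of these loops $\delta$ acts trivially on $\Lambda$. So a class $\zeta\in N_\RR$, viewed as a cocycle on $\pi_1(U)$, has a well defined value $\zeta(\delta)\in\Lambda_\RR$. The curve $\delta$ lifts to $27$ disjoint circles in $C$, over which $\zeta$ has periods $\zeta(\delta)\cdot l$. The Dehn twist along $\delta$ lifts to the product of the twists along these circles. It acts on $N$ as $1+L_\delta$, and all products $L_\delta L_{\delta'}$ vanish. By the Picard--Lefschetz formula and (\ref{six}),
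$$
\langle\zeta,L_\delta\zeta\rangle=\pm6\,Q_\delta(\zeta)\;,\qquad\hbox{where}\quad Q_\delta(\zeta)=(\zeta(\delta),\zeta(\delta))\;,
$$
and the sign is the same for all $\delta$.

A cocycle represents an element of $N_\RR$ if and only if $\zeta(g_i)\in(g_i-1)\Lambda_\RR$ for all $i$. Hence $\zeta(\delta_i)=c_ir_i$ with $c_i\in\RR$ for $i\leq6$, and
$$
c(\zeta)=\sum_{i=1}^6c_ir_i=-\zeta(\delta_7)\in D_\RR\;.
$$
The map $c:N_\RR\to D_\RR$ is surjective. Indeed, given $x=\sum c_ir_i\in D_\RR$, one can put $\zeta(g_{2i-1})=c_ir_i$ for $i\leq6$, $\zeta(g_{13})=-x$, and $\zeta(g_{2i})=0$ for all $i$. The forms $Q_\delta$ factor through $c$, and their sum is positive definite on $D_\RR$. So the $4$-dimensional space $K=\ker c$ is the kernel of $\sum L_\delta$. The image of this operator is $K^\perp$ and its square is zero, whence $K$ is Lagrangian.

The Lagrangian $K$ identifies the Siegel space of $N$ with a tube domain in the space of complex quadratic forms on $D_\RR$. With a suitable normalization, $1+L_\delta$ acts as the translation by $Q_\delta$. Let $e^{2\pi\sqrt{-1}z_\delta}$ be local equations of the eleven boundary divisors. By the nilpotent orbit theorem, \cite[Theorem 4.12]{Schmid}, the period map is the sum of $\sum z_\delta Q_\delta$ and a function of these local equations which is holomorphic at the origin. Its derivatives in the variables $z_\delta$ tend to the forms $Q_\delta$. It remains to show that these forms span the space of quadratic forms on $D_\RR$.

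The nonzero products of distinct basis roots are $(r_i,r_{i+1})=-1$ for $i\leq4$, $(r_2,r_6)=(r_4,r_6)=-1$ and $(r_3,r_6)=1$. Therefore the span of the $Q_\delta$ contains
\begin{equation}
\label{forms}
c_1^2,\;\dots,\;c_6^2,\quad c_1c_2,\quad c_2c_3,\quad c_3c_4,\quad c_6(c_2-c_3+c_4)\;.
\end{equation}
Let $c_0$ be the common value of the three sums in (\ref{D}). Then $c_0,c_1,c_2,c_3$ are coordinates on $D_\RR$, and $c_{i+3}=c_0-c_i$ for $i=1,2,3$. Suppose that a linear functional $f$ vanishes on the forms (\ref{forms}), and put $f(c_0^2)=2e$. The identity $c_{i+3}^2-c_i^2=c_0^2-2c_0c_i$ gives $f(c_0c_i)=e$ for $i=1,2,3$. The identity $c_3c_4=c_0c_3-c_1c_3$ gives $f(c_1c_3)=e$. Finally,
$$
0=f\bigl((c_0-c_3)(c_0-c_1+c_2-c_3)\bigr)=(2e-e+e-e)-(e-e)=e\;.
$$
So $f$ vanishes on all ten quadratic monomials in $c_0,c_1,c_2,c_3$.
\end{proof}

\begin{theorem}
\label{curves}
Suppose that $d_4/d_2$ is even. Then there exist an odd integer $n$ and a nonempty open subset of $\goH$ such that, for each $\tau$ in this subset, there is a morphism from a nonsingular connected projective curve $C$ to $X_\tau$ which takes $[C]$ to $n\theta_3$.
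\end{theorem}

\begin{proof}
Put $q_i=d_4/d_i$, so that $q_1$ and $q_2$ are even. In the notation of Lemma \ref{type}, the integer $n=b_1b_2b_3b_4/4$ is odd, and all the numbers $nq_i/b_i$ are integers. Define an embedding $H^\vee\to N$ by
$$
x_i\mapsto\frac{nq_i}{b_i}\,\lambda_i\;,\qquad y_i\mapsto\mu_i\;.
$$
The cup product pulls back to $n\gamma$. Hence the embedding identifies the Siegel space of $N$ with $\goH$. If $\tau$ is the period point of a cover $C$, then
$$
H^1(X_\tau,\ZZ)=H^\vee\longrightarrow N\subset H^1(C,\ZZ)
$$
is a morphism of Hodge structures. It is induced by a homomorphism from the Jacobian of $C$ to $X_\tau$, and so by a morphism $C\to X_\tau$. The image of $[C]$, viewed as a skew form on $H^\vee$, is the pull-back $n\gamma$ of the cup product. By Lemma \ref{dominant}, such points $\tau$ fill a nonempty open subset of $\goH$.
\end{proof}

\section{The image of the cycle class map}

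\begin{theorem}
\label{main}
Let $A$ be an abelian fourfold with a polarization of type $(d_1,d_2,d_3,d_4)$, and let $k\in\{2,3\}$. The class $2\theta_k$ is algebraic on $A$, and so is $\theta_k$ if $d_{k+1}/d_{k-1}$ is even. If $A$ is very general, then the image of $CH^k(A)$ in $H^{2k}(A,\ZZ)$ is
$$
\ZZ\,\theta_k\quad\hbox{if $d_{k+1}/d_{k-1}$ is even,}\qquad
2\ZZ\,\theta_k\quad\hbox{if $d_{k+1}/d_{k-1}$ is odd.}
$$
\end{theorem}

\begin{proof}
In view of Theorem \ref{negative} and Section \ref{notation}, we only have to construct the required cycles over a nonempty open subset of $\goH$. We may assume that $d_1=1$.

Let $k=3$. The sublattice of $H$ spanned by the vectors $(d_4/d_i)e_i$ and $f_i$ defines an isogeny $A'\to A$. The class $\ell/d_4$ is a principal polarization on $A'$, and the minimal curve class of $A'$ maps to $\theta_3$. A general principally polarized abelian fourfold is the Prym variety of an \'etale double cover, \cite{Beauville}, and the Abel--Prym curve has twice the minimal class, \cite[Chapter 12]{BL}. Hence $2\theta_3$ is algebraic. If $d_4/d_2$ is even, an odd multiple of $\theta_3$ is algebraic by Theorem \ref{curves}, and then so is $\theta_3$.

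Let $k=2$. We use a semi-homogeneous bundle in the sense of \cite{Mukai}. Replacing $e_1$ by $d_2e_1$ in the basis of $H$, we obtain an isogeny $f:A'\to A$ of degree $d_2$ and a line bundle $L$ on $A'$ with $f^*\ell=d_2\,c_1(L)$. The bundle $f^*f_*L$ is a sum of $d_2$ translates of $L$. Since the cohomology of $A$ is torsion free,
$$
c_2(f_*L)=\binom{d_2}{2}\frac{\ell^2}{d_2^2}=(d_2-1)\,\theta_2\;.
$$
The class $\ell^2=2d_2\theta_2$ is algebraic as well. Therefore $2\theta_2$ is always algebraic, and $\theta_2$ is algebraic if $d_2$ is even.

It remains to treat the case where $d_2$ is odd and $d_3$ is even. Suppose first that the type is $(1,1,2,2)$, and let $C\to X_\tau$ be as in Theorem \ref{curves}. The sum map $C\times C\to X_\tau$ takes the fundamental class to $n\gamma\wedge n\gamma$. It factors through the double cover $C\times C\to\Sym^2C$. So the image of $[\Sym^2C]$ is
$$
\frac{n^2}{2}\,\gamma\wedge\gamma=n^2\sum_{i<j}\frac{4}{d_id_j}\,t_i\wedge t_j=n^2\theta_2\;.
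$$
As $n$ is odd, $\theta_2$ is algebraic for this type.

In general, the sublattice of $H^\vee$ spanned by $x_1$, $d_2x_2$, $(d_3/2)x_3$, $(d_4/2)x_4$ and the $y_i$ defines an isogeny $A\to A''$, such that $\ell$ is the pull-back of a polarization of type $(1,1,2,2)$. The minimal class in $H^4(A'',\ZZ)$ pulls back to $\ell^2/2=d_2\theta_2$. This is an odd multiple of $\theta_2$, and the proof is complete.
\end{proof}

The classes $\theta_1$ and $\theta_4$ are always algebraic. Thus the integral Hodge conjecture holds for a very general fourfold of type $(d_1,d_2,d_3,d_4)$ exactly when $d_3/d_1$ and $d_4/d_2$ are both even. For the smallest types the answer is as follows.
$$
\begin{array}{c|c|c}
\hbox{type}&\theta_2&\theta_3\\ \hline
(1,1,1,1)&\hbox{not algebraic}&\hbox{not algebraic}\\
(1,1,1,2)&\hbox{not algebraic}&\hbox{algebraic}\\
(1,1,2,2)&\hbox{algebraic}&\hbox{algebraic}\\
(1,2,2,2)&\hbox{algebraic}&\hbox{not algebraic}
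\end{array}
$$
The first row is the theorem of \cite{EGFS}. The second and the fourth rows show that the integral Hodge conjecture for curve classes can hold on an abelian variety and fail on its dual.

The obstruction extends to higher dimensions.

\begin{corollary}
Let $A$ be a very general abelian variety of dimension $g\geq4$ and type $(d_1,\dots,d_g)$, and let $2\leq k\leq g-1$. If $d_{k+1}/d_{k-1}$ is odd, then every algebraic class in $H^{2k}(A,\ZZ)$ is an even multiple of $\theta_k$.
\end{corollary}

\begin{proof}
Put $s=\min(k-2,g-4)$, so that $k-s\in\{2,3\}$. If $m\theta_k$ is algebraic on $A$, then it is algebraic on every polarized abelian variety of the same type. Take a product $A_1\times A_2\times A_3$, where $A_1$ has type $(d_1,\dots,d_s)$ and $A_2$ is a very general fourfold of type $(d_{s+1},\dots,d_{s+4})$. Restriction to $A_1\times A_2\times\{0\}$, followed by the push-forward to $A_2$, takes $\theta_k$ to the minimal class $\theta_{k-s}$ of $A_2$. By Theorem \ref{negative}, $m$ is even.
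\end{proof}

For $g\geq5$ we do not know in general whether an odd multiple of $\theta_k$ is algebraic when $d_{k+1}/d_{k-1}$ is even. For instance, the covers used above depend on only $13$ parameters when $N$ has rank $10$, so they do not reach the general fivefold of type $(1,1,1,2,2)$.

\end{document}
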